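\documentclass[11pt]{amsart}
\usepackage[a4paper,top=3cm,bottom=2.5cm,left=3cm,right=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\title{Homogeneous subspaces in hereditary properties of binary matroids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\ms}[1]{\mathsf{#1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bias}{\operatorname{bias}}
\newcommand{\To}{\Rightarrow}
\newcommand{\step}[1]{\smallskip\noindent\emph{#1}}

\begin{document}

\begin{abstract}
We prove that every $n$-dimensional member of a proper hereditary property of binary matroids is constant on a subspace of dimension $n^{\Omega(1)}$. More generally, we prove the multicoloured geometric Erd\H{o}s--Hajnal conjecture of Chun, Douthitt, Ge, Huynh, Kroeker and Nelson over $\F_2$, for forbidden colourings of every dimension.
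\end{abstract}
\maketitle

\section{Introduction}

A growing part of extremal graph theory has an arithmetic counterpart, in which graphs are replaced by subsets of binary projective spaces and the regularity method by higher order Fourier analysis. We use the language of Grosser, Hatami, Nelson and Norin~\cite{GHNN}. A \emph{matroid} of dimension $n$ is a function $M:\F_2^n\setminus\{0\}\to\{0,1\}$. If $N$ is a matroid of dimension $d$, an \emph{$N$-instance} in $M$ is a linear injection $\phi:\F_2^d\to\F_2^n$ with $M\circ\phi=N$. We write $t(N,M)$ for the proportion of linear injections that are $N$-instances, and call $M$ \emph{$N$-free} if there are none. A set of matroids is a \emph{hereditary property} if it is closed under isomorphism and under restriction to subspaces. It is \emph{proper} if it omits some matroid.

The main theorem of~\cite{GHNN} describes \emph{almost every} member of a hereditary property. Here we ask what can be said about \emph{every} member. For graphs, the best known question of this kind is that of Erd\H{o}s and Hajnal~\cite{EH}: does forbidding one induced subgraph force a clique or a stable set of polynomial size, when a random graph has only logarithmic ones? We answer the corresponding question for binary matroids.

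\subsection*{The geometric Erd\H{o}s--Hajnal conjecture}

Call a subspace \emph{homogeneous} if $M$ is constant on its non-zero vectors. Every matroid of large dimension has a large homogeneous subspace, by the Graham--Rothschild theorem~\cite{GR}. A random matroid of dimension $n$ has none of dimension $2\log n$ or more, by the union bound. (Logarithms are in base $2$.) Chun, Douthitt, Ge, Huynh, Kroeker and Nelson conjectured that a forbidden restriction changes this, over any finite field and for any number of colours. Instances and freeness are defined for colourings just as for matroids.

\begin{conj}[\cite{CDG}]\label{conj}
Let $\chi_0$ be a colouring of the points of $PG(d-1,q)$ with colours from a finite set $\Sigma$. There is $\delta>0$ such that every $\chi_0$-free $\Sigma$-colouring of $PG(n-1,q)$ omits some colour of $\Sigma$ on a subspace of dimension $\Omega(n^\delta)$.
\end{conj}

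For $q=2$, the case of a monochromatic triangle ($d=2$) is a theorem of Hunter and Pohoata~\cite{HP}, which rests on the work of Kelley and Meka~\cite{KM}. Chun et al.\ settled the two-coloured triangle, and the rainbow triangle when $|\Sigma|=3$. Using the structure theorem of Nelson and Nomoto~\cite{NN}, they also settled one three-dimensional matroid, the claw, and its complement. For an arbitrary forbidden matroid, the only published guarantee we know of comes from Ramsey's theorem for vector spaces, whose published bounds are of tower type (see~\cite{FY}).

\subsection*{Our results}

We prove Conjecture~\ref{conj} for $q=2$.

\begin{thm}\label{t:main}
For every $d$ there exists $C$ satisfying the following. Let $\chi_0$ be a colouring of $\F_2^d\setminus\{0\}$, let $s\ge2$ and $n\ge s^C$, and let $\chi$ be a $\chi_0$-free colouring of $\F_2^n\setminus\{0\}$. Then some colour used by $\chi_0$ is absent from some $s$-dimensional subspace.
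\end{thm}

With two colours, this gives a dichotomy for hereditary properties.

\begin{cor}\label{c:hered}
For a hereditary matroid property $\mc P$ the following are equivalent:
\begin{itemize}
\item[(a)] $\mc P$ is proper,
\item[(b)] for some $\delta>0$, every $M\in\mc P$ of sufficiently large dimension $n$ has a homogeneous subspace of dimension at least $n^\delta$,
\item[(c)] every $M\in\mc P$ of sufficiently large dimension $n$ has a homogeneous subspace of dimension at least $2\log n$.
\end{itemize}
\end{cor}

Indeed, (a) implies (b) by Theorem~\ref{t:main}, and random matroids show that (c) implies (a). The theorem also has a counting form.

\begin{cor}
For every matroid $N$ there exists $C$ such that if $s\ge 2$, $\dim(M)\ge s^C$ and $t(N,M)\le2^{-s^C}$, then at least a $2^{-s^C}$ fraction of the $s$-dimensional subspaces are homogeneous in $M$.
\end{cor}

\begin{proof}
Let $n_0=s^{O(1)}$ be the dimension required by Theorem~\ref{t:main}. A random $n_0$-dimensional subspace contains an $N$-instance with probability at most $2^{n_0\dim(N)}t(N,M)\le1/2$. If it contains none, then one of its at most $2^{sn_0}$ subspaces of dimension $s$ is homogeneous.
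\end{proof}

Two remarks on the scope of Theorem~\ref{t:main} are in order.
\begin{itemize}
\item The exponent must grow with $d$, by the familiar example of a random polynomial (see~\cite{CT}). A polynomial of degree less than $d$ with no constant term has an even number of ones on every $d$-dimensional subspace. A random one vanishes on a given $s$-dimensional subspace with probability at most $2^{-\binom s{d-1}}$. Hence $C\ge d-2$. Our $C$ is far larger.
\item The proof uses the fact that binary affine subspaces are cubes. It does not settle Conjecture~\ref{conj} for $q>2$.
\end{itemize}

The proof has two parts. The first finds an \emph{affine} subspace on which some colour is exponentially sparse, at the price of replacing $n$ by $n^{\Omega(1)}$. To get an $s$-dimensional \emph{linear} subspace we need about $s$ such affine subspaces, each lying in the direction space of the one before. Plain iteration would therefore give only $s\approx\log\log n$. The second and main part is a composition theorem, Theorem~\ref{t:comp}. Informally, it says that polynomially many steps of this kind cost no more dimension than a bounded number of them. We prove it by induction on the degree of the equations imposed at each step. The complexity in the top degree is made to grow additively, and all other losses are passed to the lower degrees.

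The idea of keeping the top degree additive while allowing polynomial losses below it is not ours. It underlies the regularization of Lampert and Ziegler~\cite{LZ}. Combined with a lifting of local structure to a polynomial cell, it is central to OpenAI's quasipolynomial bound for Szemer\'edi's theorem~\cite{OAI}, and our Proposition~\ref{p:cube} is a relative of the shift comparison theorem there. We use no result from either paper. Lifting polynomials from random subspaces also appears in the work of Hatami and Lovett~\cite{HL}. Our deepest input is a recent preprint of Mili\'cevi\'c~\cite{Mil26}. His inverse theorem for the Gowers norms needs high characteristic, so we use only his theorem on multihomomorphisms, which holds over $\F_2$.

Section~\ref{s:tools} collects the tools. Section~\ref{s:moves} defines the steps to be composed and states the composition theorem. Section~\ref{s:merge} shows that two steps can be merged with additive cost in the top degree. The proofs are completed in Section~\ref{s:proofs}.

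\section{Tools}\label{s:tools}

From now on $\F=\F_2$, vector spaces are finite, subspaces contain zero, and polynomials take values in $\F$. Averages are uniform unless stated otherwise. The letters $k,K,\lambda$ denote size parameters, always at least $2$. Implied constants depend only on the degree under discussion and on constants in the hypotheses. A hypothesis such as $R\ge k^{O(1)}$ means that $R\ge k^C$ for a sufficiently large such constant $C$.

We identify a tuple $v\in U^R$ with a linear map $\F^R\to U$, and let linear maps act on tuples coordinatewise. Thus $vz\in U^r$ for $z\in(\F^R)^r$. We call the map $v\mapsto vz$ a \emph{substitution}.

A \emph{$(j,k)$-cell} is a non-empty common zero set of at most $k$ polynomials of degree at most $j$. A non-zero polynomial of degree at most $D$ is non-zero on at least a $2^{-D}$ fraction of the space. So a $(j,k)$-cell has density at least $2^{-jk}$.

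Let $D_hP(x)=P(x+h)+P(x)$. If $\deg P\le j$, its \emph{top form} $\partial P(h_1,\dots,h_j)=D_{h_1}\cdots D_{h_j}P$ is a symmetric $j$-linear form, which is zero exactly when $\deg P<j$. A $j$-linear form on $U^r$ has $r^j$ \emph{components}. These are the forms on $U$ obtained by restricting each variable to one of the $r$ coordinates. The \emph{width} of a list of polynomials on $U^r$, or of the cell they define, is the dimension of the span of all components of their top forms. This span is closed under permuting the variables. Width is not increased by taking linear combinations, substituting, fixing coordinates, or passing to a subspace of $U$.

The \emph{bias} of a $j$-linear form $\beta$ is $\E(-1)^\beta\ge0$. For $j\ge2$, its \emph{partition rank} is the least number of terms needed to write it as a sum of products of two multilinear forms in complementary non-empty sets of variables. Bias does not decrease when the variables are restricted to subspaces, and partition rank at most $k$ implies bias at least $2^{-k}$; see~\cite{Lov}. In particular, the bias of a form is at most that of each component.

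The Gowers norms of $f:X\to\mathbb R$ are given by $\|f\|_{U^j}^{2^j}=\E_{x\in X,h\in X^j}\prod_{\omega\in\F^j}f(x+h\omega)$. Suppose that $|b_i|\le1$ and that $b_i$ does not depend on $y_i$. Then $j$ applications of the Cauchy--Schwarz inequality give
\begin{equation}\label{e:cs}
\Big|\E_y f(y_1+\dots+y_j)\prod_{i}b_i(y)\Big|\le\|f\|_{U^j},\qquad
\Big|\E_y(-1)^{\beta(y)}\prod_{i}b_i(y)\Big|\le\bias(\beta|_X)^{1/2^j}.
\end{equation}
Here the $y_i$ range over $X$ in the first inequality, and over any cosets of $X$ in the second. A polynomial of degree at most $j$ in $(y_1,\dots,y_j)$ is the sum of a component of its top form and of functions that each omit a variable. Consequently $|\E(-1)^P|\le\bias(\partial P)^{1/2^j}$ and $|\E f(-1)^P|\le\|f\|_{U^{j+1}}$ whenever $\deg P\le j$.

We also need the symmetry argument of Green and Tao~\cite{GT} and Samorodnitsky~\cite{Sam}. If $B$ is bilinear, $|b_i|\le1$, and $x,y$ range over cosets of $X$, then
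\begin{equation}\label{e:sym}
\big|\E_{x,y}b_1(x)b_2(y)b_3(x+y)(-1)^{B(x,y)}\big|^8\le\bias\big((B+B^{\ms T})|_X\big).
\end{equation}
To see this, translate so that $x,y\in X$, duplicate $y$ by Cauchy--Schwarz, and fix $x+y+y'$. What remains is $(-1)^{(B+B^{\ms T})(y,y')}$ times a function of $y$ and a function of $y'$, so \eqref{e:cs} applies.

The next four theorems are the substantial results that we quote.

\begin{thm}[Janzer~\cite{Jan}, Mili\'cevi\'c~\cite{Mil19}]\label{t:rank}
For $j\ge2$, a $j$-linear form of bias at least $2^{-k}$ has partition rank at most $k^{O(1)}$.
\end{thm}

A map $\gamma$ between subsets of vector spaces \emph{respects} a quadruple with $x_1+x_2+x_3+x_4=0$ in its domain if $\sum\gamma(x_i)=0$. The following is the standard consequence of the Balog--Szemer\'edi--Gowers theorem~\cite{Gow} and the polynomial Freiman--Ruzsa theorem~\cite{GGMT}.

\begin{thm}\label{t:pfr}
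If a map from a subset of $X$ to a vector space respects at least $2^{-k}|X|^3$ quadruples, then it agrees with an affine map at $2^{-O(k)}|X|$ or more points.
\end{thm}

\begin{thm}[Mili\'cevi\'c~\cite{Mil26}]\label{t:multi}
Let $A\subseteq X^i$ have density at least $2^{-k}$. Let $\gamma$ be a map from $A$ to a vector space which respects every quadruple in $A$ that has sum zero and varies in only one of the $i$ coordinates. Then $\gamma$ agrees with a multiaffine map on at least a $2^{-k^{O(1)}}$ fraction of $X^i$.
\end{thm}

A subset of an affine space is \emph{$(a,K)$-spread} if its density on every affine subspace of codimension at most $K$ is at most $a$ times its overall density. The next statement combines the two main theorems of \cite[Section 2]{KM}.

\begin{thm}[Kelley and Meka]\label{t:km}
There are absolute constants $\eps\in(0,1)$ and $C$ satisfying the following. Let $A,B\subseteq X$ be $(1+\eps,k^C)$-spread sets of density at least $2^{-k}$. Let $\mu$ be the density function, of mean $1$, of the sum of random elements of $A$ and $B$. Then $\|\mu-1\|_k\le1/4$.
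\end{thm}

We use it through the following lemma. The decomposition in the proof is due to Jaber, Liu, Lovett, Ostuni and Sawhney~\cite{JLL}.

\begin{lem}\label{l:rect}
Let $f_1,f_2,g,g':X\to[0,1]$ satisfy $\E_{x,t}(g-g')(x)f_1(t)f_2(x+t)\ge2^{-k}$. Then $g-g'/3$ has average at least $2^{-k-3}$ on an affine subspace of codimension $k^{O(1)}$.
\end{lem}

\begin{proof}
By linearity we may assume that $f_1=1_A$ and $f_2=1_B$. Both sets have density at least $2^{-k}$, and $(g-g')(a+b)$ has average at least $2^{-k}$ on $A\times B$. A \emph{rectangle} is a product of subsets of two cosets of one subspace, with densities measured in these cosets. Let $p=10k$, and let $K=k^{O(1)}$ be large. We claim that all but a $2^{-k-2}$ fraction of $A\times B$ can be partitioned into rectangles of codimension $k^{O(1)}$ whose sides are $(1+\eps,K)$-spread and have density at least $2^{-k-2p^2}$.

Put $\eps'=\eps/10$. By repeated density increments, a set of density $\alpha$ meets some affine subspace of codimension $O(K\log(2/\alpha))$ in a $(1+\eps',K)$-spread set of density at least $\alpha$. Removing such pieces greedily, we \emph{$K$-split} the set: all but a $2^{-p}$ fraction of it is partitioned into spread pieces of density at least $2^{-p}\alpha$. Given a rectangle, do the following.
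\begin{enumerate}
\item $K'$-split the first side.
\item For each piece, cut the second side along the cosets of the subspace of that piece.
\item $K$-split each resulting part.
\item For each new piece, cut the piece from (1) along the cosets of the new subspace.
\end{enumerate}
Here $K'=k^{O(1)}$ exceeds $K$ plus the codimensions in (3). In (2) and (4) discard the parts whose density has dropped by a factor of more than $2^p$. In all we discard at most a $4\cdot2^{-p}$ fraction of the rectangle. In (4), every coset has density at most $1+\eps'$ times the average, so at least two thirds of them have density at least $1-2\eps'$ times the average. These give rectangles with both sides $(1+\eps,K)$-spread. The others carry at most a third of the mass, and we repeat the procedure on them. After $p$ rounds the claim follows.

On one of the rectangles, $(g-g')(a+b)$ has average at least $2^{-k-1}$. By Theorem~\ref{t:km}, the density $\mu$ of $a+b$ on its affine subspace satisfies $\|\mu-1\|_p\le1/4$. Hence the points with $|\mu-1|>1/2$ contribute at most $2^{-p}$ to $\E|\mu-1|$. On this subspace, therefore, $2^{-k-1}\le\frac32\E g-\frac12\E g'+2^{-p}$.
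\end{proof}

The argument for the next lemma is due to Gowers~\cite{Gow}.

\begin{lem}\label{l:lin}
Let $i\ge0$, let $f_\omega:X\to[-1,1]$ for $\omega\in\F^i$, and put $f^h(x)=\prod_\omega f_\omega(x+h\omega)$. Suppose that for at least a $2^{-k}$ fraction of $h\in X^i$ we are given linear forms $\gamma_1(h),\dots,\gamma_k(h)$ at which $f^h$ has Fourier coefficients of absolute value at least $2^{-k}$. Then $\gamma=(\gamma_1,\dots,\gamma_k)$ agrees with a multiaffine map on at least a $2^{-k^{O(1)}}$ fraction of $X^i$.
\end{lem}

\begin{proof}
Fix all but one coordinate $t$ of $h$, and let $A$ be a set of admissible $t$ of density $\alpha$. Multiplying the $k$ coefficients, we find $u,u':X^k\to[-1,1]$ with $|\E_xu(x)u'(x+\bar t)(-1)^{\gamma(t)x}|\ge2^{-k^2}$ for $t\in A$, where $\bar t=(t,\dots,t)$. Put $\phi_y(t)=1_A(t)(-1)^{\gamma(t)y}$. Squaring and averaging gives
\[
\alpha2^{-2k^2}\le\E_{x,y,t}\,u(x)u(x+y)\,u'(x+\bar t)u'(x+y+\bar t)\,\phi_y(t).
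\]
Replace $(x,t)$ by $(x+\bar t_1,t_1+t_2)$. By \eqref{e:cs} the right side is at most $\E_y\|\phi_y\|_{U^2}$. Moreover, $|X|^3\,\E_y\|\phi_y\|_{U^2}^4$ counts the quadruples in $A$ respected by $\gamma$. So by Theorem~\ref{t:pfr}, $\gamma$ is affine on a subset of $A$ of density $(\alpha2^{-k^2})^{O(1)}$. Do this on every dense line, in each of the $i$ directions in turn, and apply Theorem~\ref{t:multi}.
\end{proof}

We finish with two elementary lemmas.

\begin{lem}\label{l:prune}
Let $Y$ be the zero set of a space $\mc Q$ of polynomials, and let $\E F1_Y\ge\delta>0$. Then some $Q\in\mc Q$ satisfy $|\E F(-1)^Q|\ge\delta/2$, and the common zero set $Y'$ of all such $Q$ satisfies $\E F1_{Y'}\ge\delta/2$.
\end{lem}

\begin{proof}
Expand $1_Y=\E_{Q\in\mc Q}(-1)^Q$. This shows that such $Q$ exist; let $\mc Q'$ be their span. The terms outside $\mc Q'$ contribute at most $\delta/2$, and the rest contribute $(|\mc Q'|/|\mc Q|)\,\E F1_{Y'}$.
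\end{proof}

\begin{lem}\label{l:sample}
Let $f:U^r\to[-1,1]$, and let $U'$ be a random $R$-dimensional subspace of $U$. Then $\E(\E_{U'^r}f-\E_{U^r}f)^2\le2^{2r+3-R}$.
\end{lem}

\begin{proof}
Expand the square. A random $2r$-tuple from $U'$ and one from $U$ are each linearly independent with probability at least $1-2^{2r-R}$, and conditioned on this they have the same distribution.
\end{proof}

Thus if $r\le k$ and $R\ge k^{O(1)}$, then with probability at least $1-2^{-k}$ any $2^k$ given averages are all preserved to within $2^{-k}$. We refer to this as \emph{sampling}.

\section{Cells and moves}\label{s:moves}

Fix a vector space $G$. A \emph{class} is a set $\ms P$ of subspaces of $G$, and $\ms P^R$ denotes the set of its $R$-dimensional members. An \emph{$r$-family} is a class of $r$-dimensional subspaces. We identify it with the set of ordered bases of its members, a subset of $G^r$. For an $r$-family $\mc F$, let $\ms D(\mc F,\theta)$ be the class of $U$ such that $\mc F$ has density at least $\theta$ in $U^r$.

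\begin{definition}\label{d:move}
Fix a degree $j\ge1$ and parameters $(k,C)$. A subspace $U$ \emph{moves to} a class $\ms Q$ if, for every $R\ge k^C$ with $R^C\le\dim U$, there is a $(j,R^C)$-cell in $U^R$ in which $\ms Q^R$ has density at least $2^{-k^C}$.

We write $\ms P\To_j\ms Q$ if there are classes $\ms P_0,\dots,\ms P_b=\ms Q$ with $0\le b\le C$ such that $\ms P_0$ contains all members of $\ms P$ of dimension at least $k^C$, and every member of $\ms P_{i-1}$ moves to $\ms P_i$. If $b=0$ we write $\ms P\sqsubseteq\ms Q$.
\end{definition}

It is important that the density $2^{-k^C}$ does not depend on $R$. The relation $\To_j$ is preserved when $j$, $k$ or $C$ is increased, and it is transitive at the cost of doubling $C$. We usually omit $C$, which is then a constant, and we may replace $k$ by $k^{O(1)}$ freely. Whenever we prove $\{U\}\To_j\ms Q$ for each $U\in\ms P$ separately, the number $b$ of moves will be the same for all $U$. Taking unions then gives $\ms P\To_j\ms Q$.

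A \emph{box} in $U^r$ is a coset $u+W^r$ with $W\le U$. By its \emph{codimension} we mean that of $W$ in $U$. It is \emph{tight} if $u$ is a basis of $U/W$. Equivalently, it equals $B_\pi=\{v:\pi v=\mathrm{id}\}$ for a linear surjection $\pi:U\to\F^r$. We use two facts.
\begin{itemize}
\item[(B1)] If an $r$-family has density $\theta$ in a tight box, then it has density at least $\theta/4$ in $U^r$. Indeed, a random tuple is a basis of $U/W$ with probability more than $1/4$, and it then spans a uniformly random complement of $W$.
\item[(B2)] If a set of independent tuples has density $\theta>0$ in $Y\subseteq U^r$, then it has density at least $\theta$ in some non-empty $Y\cap B_\pi$. Indeed, all independent tuples lie in the same number of tight boxes, and the other tuples lie in none.
\end{itemize}

Our basic move makes a list of polynomials constant while preserving an average. Part (a) below is a version for boxes of a result of Cohen and Tal~\cite{CT}.

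\begin{lem}\label{l:part}
Let $P_1,\dots,P_k$ be polynomials of degree at most $j$ on $U^r$, where $r\le k$ and $\dim U\ge(kR)^{O(1)}$.
\begin{itemize}
\item[(a)] $U^r$ can be partitioned into boxes $z+V^r$ with $\dim V=R$ on which all $P_a$ are constant.
\item[(b)] Let $j\ge1$ and $R>r$. Let $B\subseteq U^r$ be a box of codimension at most $k$, and let $F:B\to[-1,1]$ have average at least $\delta\ge2^{-k}$. Then there is a $(j,(kR)^{O(1)})$-cell in $U^R=U^r\times U^{R-r}$ in which at least a $\delta/4$ fraction of the tuples $(u,w)$ have the following properties: $(u,w)$ is independent, $B'=u+\langle w\rangle^r$ lies in $B$, all $P_a$ are constant on $B'$, and $\E_{B'}F\ge\delta/4$. If $j\ge2$, the width of this cell is at most that of $P_1,\dots,P_k$.
\end{itemize}
\end{lem}

\begin{proof}
(a) We use induction on $j$, the case $j=0$ being trivial. Consider the $N$-tuples in $U$ on whose span all components of all $\partial P_a$ vanish. They form a $(j,kr^jN^j)$-cell. Dependent tuples have density at most $2^{N-\dim U}$, so for $\dim U\ge(kN)^{O(1)}$ the cell contains a basis of an $N$-dimensional subspace $V$. On each coset of $V^r$ the $P_a$ have degree less than $j$. Take $N=(kR)^{O(1)}$ and apply the induction hypothesis to each coset.

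(b) Let $B$ be a coset of $W^r$, let $N=(kR)^{O(1)}$, and choose $(u,w)\in B\times W^N$ at random. It is independent with probability at least $1-\delta/2$. The polynomials $z\mapsto P_a(u+wz)$ on $(\F^N)^r$ have $(kR)^{O(1)}$ coefficients. As a function of $(u,w)$, each coefficient is a sum of substitution instances of some $P_a$. For each possible list of coefficients fix a partition as in (a), with $\dim V=R-r$. Choose a random part, and let $B'$ be its image under $z\mapsto u+wz$. A random point of $B'$ is uniform in $B$. So the quantity that equals $\max(\E_{B'}F,0)$ when $(u,w)$ is independent, and $0$ otherwise, has expectation at least $\delta/2$.

Fix a list of coefficients and a part for which this remains true. After an invertible substitution we have $B'=u+\langle w_1,\dots,w_{R-r}\rangle^r$. Fix the other $w_l$ as well, again without lowering the expectation. The remaining coordinates range over the required cell.
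\end{proof}

Note that $B'$ is a tight box in $\langle u,w\rangle^r$. The next proposition is the analytic part of the proof.

\begin{prop}\label{p:cube}
Let $i\ge1$ and $r\le k$, and let $B=u+W^r$ be a box of codimension at most $k$ in $U^r$. Suppose that $g,g',J_\omega:B\to[0,1]$ and $H:(W^r)^i\to[0,1]$ satisfy
\begin{equation}\label{e:cube}
\E_{x\in B,\;h\in(W^r)^i}\,(g-g')(x)\,H(h)\prod_{\omega\in\F^i\setminus\{0\}}J_\omega(x+h\omega)\ge2^{-k}.
\end{equation}
Let $\ms Q$ be the class of $U'$ such that $U'^r$ has a tight box $B'\subseteq B$ with $\E_{B'}(g-3^{-i}g')>0$. Then $\{U\}\To_i\ms Q$, in $i$ moves.
\end{prop}

\begin{proof}
Write $h=(h',t)$ and put
\[
f^{h'}(x)=(g-g'/3)(x)\prod_{\omega\in\F^{i-1}\setminus\{0\}}J_{(\omega,0)}(x+h'\omega).
\]
For at least a $2^{-k-1}$ fraction of $h'$, the average over $x$ and $t$ in \eqref{e:cube} is at least $2^{-k-1}$. For such $h'$, the factors $J_{(\omega,1)}$ form a function of $x+t$. So Lemma~\ref{l:rect} gives an affine subspace $Y_{h'}\subseteq B$ of codimension $k^{O(1)}$ with $\E_Bf^{h'}1_{Y_{h'}}\ge2^{-k^{O(1)}}$. By Lemma~\ref{l:prune}, we may assume that $f^{h'}$ has a Fourier coefficient of size at least $2^{-k^{O(1)}}$ at the linear part of each equation defining $Y_{h'}$. Apply Lemma~\ref{l:lin} to the linear parts, and the pigeonhole principle to the constant terms. We obtain a set $A$ of $h'$ of density $2^{-k^{O(1)}}$, a multiaffine map $\Gamma$ and a vector $c$ such that
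\[
Y_{h'}=\{x\in B:\Gamma(h')(x+u)=c\}\qquad\text{for }h'\in A.
\]

The coordinates of $\Gamma(h')(x+u)$ are polynomials of degree at most $i$ on the box $B\times(W^r)^{i-1}$. Extend them to $U^{ri}$ and apply Lemma~\ref{l:part}(b) with $F=1_A(h')f^{h'}(x)1_{Y_{h'}}(x)$. Then $U$ moves to subspaces that carry a box $(x_0,h_0)+W'^{ri}$ on which $\Gamma(h')(x+u)=c$ identically, and on which $1_A(h')f^{h'}(x)$ has average at least $2^{-k^{O(1)}}$. After absorbing $h_0$ into the functions, this is \eqref{e:cube} for the box $x_0+W'^r$, with $i-1$, $g'/3$ and $k^{O(1)}$ in place of $i$, $g'$ and $k$. If $i=1$, this box is tight and we have reached $\ms Q$. Otherwise we repeat.
\end{proof}

We can now state the composition theorem.

\begin{thm}\label{t:comp}
For every $j\ge1$ there is $\eps_j>0$ such that for every $C$ there is $C'$ satisfying the following. Let $r,T\le k$, and let $\mc F_0,\dots,\mc F_T$ be $r$-families such that
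\[
\ms D(\mc F_t,\eps_j)\To_j\ms D(\mc F_{t+1},1/2)\qquad(0\le t<T)
\]
with parameters $(k,C)$. Then $\ms D(\mc F_0,1/2)\To_j\ms D(\mc F_T,\eps_j)$ with parameters $(k,C')$, in a number of moves that depends only on $j$.
\end{thm}

\begin{proof}[Proof for $j=1$]
We take $\eps_1=1/32$. For an $r$-family $\mc F$, let $\ms L(\mc F,\theta,K)$ be the class of $U$ such that $\mc F$ has density at least $\theta$ in a $(1,K)$-cell of $U^r$. We make two observations.

(i) \emph{Every $U\in\ms L(\mc F,\theta,K)$ has a subspace of codimension at most $rK$ in $\ms D(\mc F,\theta/4)$.} By (B2) we may intersect the cell with some $B_\pi$. The result is a union of cosets of $W^r$, where $W$ has codimension at most $rK$ in $\ker\pi$. Each coset is a tight box in its span. Apply (B1) to the best one.

(ii) \emph{Let $r\le K$ and $R\ge K^{O(1)}$. If at least a $2^{-K}$ fraction of the $R$-dimensional subspaces $U'\le U$ lie in $\ms L(\mc F,\theta,K)$, then $U\in\ms L(\mc F,\theta-2^{-K},K)$.} Let $\tau=2^{-10K}$, and let $\Gamma$ be the set of the at most $\tau^{-2}$ linear forms on $U^r$ at which $|\widehat{1_{\mc F}}|\ge\tau$. Write $1_{\mc F}=g_1+g_2$, where $g_1$ is the part of the Fourier expansion on $\Gamma$. Then $\|g_2\|_{U^2}^4\le\tau^2$ and $|g_2|\le2/\tau$. A non-zero form vanishes on $U'^r$ with probability at most $2^{-R}$. By this and sampling, we can choose $U'\in\ms L(\mc F,\theta,K)$ such that $\|g_2\|^4_{U^2}\le2\tau^2$ on $U'^r$, and any $K+1$ independent elements of $\Gamma$ stay independent on $U'^r$. Let $x+V'$ be the cell in $U'^r$. Let $V\le U^r$ be the common kernel of the elements of $\Gamma$ that vanish on $V'$. Then $V$ has codimension at most $K$. The function $g_1$ has the same average on $x+V$ as on $x+V'$, and both averages of $g_2$ are at most $2^{K+1}\tau^{1/2}$ in absolute value. This proves (ii).

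Let $\ms P_0,\dots,\ms P_b$ be the chain given for the step from $t$ to $t+1$. We claim that
\[
\ms P_i\sqsubseteq\ms L\big(\mc F_{t+1},\tfrac12-\tfrac{b-i}{4C},k^{O(1)}\big).
\]
This is clear for $i=b$. Assume it for $i$, let $U\in\ms P_{i-1}$, and take a large $R=k^{O(1)}$. By (i), applied to $\ms P_i^R$, some subspace of $U$ of codimension $k^{O(1)}$ lies in $\ms D(\ms P_i^R,2^{-k^C-2})$. Applying (ii) to this subspace proves the claim for $i-1$.

By the claim and (i), every member of $\ms D(\mc F_t,1/32)$ of dimension at least $k^{O(1)}$ has a subspace of codimension $k^{O(1)}$ in $\ms D(\mc F_{t+1},1/16)$. Codimensions add, so after $T$ steps we have a subspace $U'\in\ms D(\mc F_T,1/16)$ of codimension $k^{O(1)}$. By sampling, the cells $U'^R$ give a single move to $\ms D(\mc F_T,1/32)$.
\end{proof}

\section{Width and merging of cells}\label{s:merge}

Throughout this section $j\ge2$, and we assume Theorem~\ref{t:comp} for $j-1$. Top forms and widths refer to degree $j$, so cells of lower degree have width zero.

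For an $r$-family $\mc F$, let $\ms T(\mc F,\theta,\kappa,k)$ be the class of $U$ such that $\mc F$ has density at least $\theta$ in some $(j,k)$-cell of $U^r$ of width at most $\kappa$. If the last argument is omitted, it is $\kappa r^j+r^2$. The main result of this section replaces a cell followed by a second cell, which may depend arbitrarily on the outcome of the first, by a single cell. The widths add, and the price is paid in moves of lower degree.

\begin{prop}\label{p:merge}
Let $c=3^{1-j}/32$. Let $\mc F$ be an $r$-family, let $r,\kappa,\kappa'\le k$ and $\theta,\eta\ge2^{-k}$, and let $K\ge R\ge k^{O(1)}$. Put $\mc H=\ms T(\mc F,\theta,\kappa',k)^R$. Then
\[
\ms T(\mc H,\eta,\kappa,K)\To_{j-1}\ms T(\mc F,c\theta,\kappa+\kappa')
\]
with size parameter $K$.
\end{prop}

We begin by making the first cell pseudorandom.

\begin{definition}
A set $Y\subseteq U^R$ is a \emph{regular cell of width at most $\kappa$} if it is the zero set, inside a tight box $B_\pi$, of a space $\mc I$ of polynomials of degree at most $j$ that is closed under substitutions, and the following holds. There is a space $\mc M$ of $j$-linear forms on $U$, closed under permuting the variables, such that $\dim\mc M\le\kappa$ and
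\begin{itemize}
\item[(R1)] $\mu(v_1,\dots,v_j)\in\mc I$ for every $\mu\in\mc M$,
\item[(R2)] every non-zero $\Phi\in\mc I$ has a non-zero top form, with all components in $\mc M$,
\item[(R3)] every non-zero $\mu\in\mc M$ has bias at most $2^{-R^{j+2}}$ on $W=\ker\pi$.
\end{itemize}
\end{definition}

\begin{lem}\label{l:reg}
Let $2j<R\le K$. Let $Y_0\subseteq U^R$ be a $(j,K)$-cell in which a set $\mc H$ of independent tuples has density at least $\eta\ge2^{-K}$. Suppose that the components of the top forms of its equations lie in a permutation-closed space $\mc M_0$ of dimension at most $K$, spanned by $\kappa$ forms together with forms of bias at least $2^{-R}$. Let $\ms Q$ be the class of $U'$ such that $\mc H$ has density at least $\eta/2$ in a regular cell of $U'^R$ of width at most $\kappa$. Then $\{U\}\To_{j-1}\ms Q$ with size parameter $K$.
\end{lem}

\begin{proof}
We may take $G=U$. Let $\mc I_0$ be spanned by the substitution instances of the equations of $Y_0$ and of the polynomials $\mu(v_1,\dots,v_j)$ with $\mu\in\mc M_0$. An instance $P(vz)$ has degree at most $j$ in the entries of $z$, so $\dim\mc I_0\le K^{O(1)}$. By (B2) and averaging, $\mc H$ has density at least $\eta$ in a level set $Y$ of $\mc I_0$ inside a tight box $B_\pi$. Then $F=1_Y(1_{\mc H}-\eta/2)$ has average $\delta\ge2^{-K^{O(1)}}$ on $B_\pi$.

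For $U'\le U$ with $\pi(U')=\F^R$, put $W'=U'\cap\ker\pi$ and $B'=B_\pi\cap U'^R$. Let $\tau(U')$ be the dimension of $\mc M_0|_{W'}$ plus the dimension of $\mc I_0|_{B'}$ modulo constants. Put $T=\tau(U)+1$ and $\rho=16^{-T-1}2^{-R^{j+2}}$. Call $U'$ \emph{$a$-stable} if
\begin{itemize}
\item[(i)] every $\mu\in\mc M_0$ vanishes on $W'$ or has bias at most $a\rho$ on $W'$, and
\item[(ii)] every $\Phi\in\mc I_0$ whose top form vanishes on $W'^R$ is constant on $B'$.
\end{itemize}
For $1\le a\le16^{T+1}$, let $\ms S(t,a)$ be the class of such $U'$ for which $\E_{B'}F\ge\delta/a$, and which are $a$-stable or satisfy $\tau(U')<T-t$.

Every $U'\in\ms S(t,a)$ moves to $\ms S(t+1,4a)$ in degree $j-1$. If (ii) fails for $\Phi$, then $\Phi$ has degree less than $j$ on $B'$. We make it constant by Lemma~\ref{l:part}(b), and $\tau$ drops. If (i) fails for $\mu$, then by Theorem~\ref{t:rank} the form $\mu|_{W'}$ is a sum of $K^{O(1)}$ products of forms $\alpha$ in fewer than $j$ variables. Fix $u\in B'$, and use Lemma~\ref{l:part}(b) to make all the polynomials $\alpha(v_1+u_1,v_2+u_2,\dots)$ constant. Then every $\alpha$ vanishes on the new $W'$, hence so does $\mu$, and again $\tau$ drops. Finally, if $U'$ is $a$-stable we pass to a random subspace and use sampling.

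Sampling applies because all the conditions above can be read off, to the accuracy required, from $2^{K^{O(1)}}$ averages over $U'^R$ known to within $2^{-K^{O(1)}}$. Here we use that a non-constant polynomial takes each value with density at least $2^{-j}$. For the same reason, for a large $N=K^{O(1)}$,
\[
\ms S(t,a)\sqsubseteq\ms D(\ms S(t,2a)^N,1/2)\qquad\text{and}\qquad\ms D(\ms S(t,a)^N,\eps_{j-1})\sqsubseteq\ms S(t,2a).
\]
So Theorem~\ref{t:comp} for $j-1$ applies to the families $\ms S(t,2\cdot16^t)^N$. As $U\in\ms S(0,1)$, we get $\{U\}\To_{j-1}\ms S(T,4\cdot16^T)$.

Let $U'$ belong to this last class. It is stable, since $\tau\ge0$, and $\mc H$ has density at least $\eta/2$ in the non-empty set $Y\cap B'$. It remains to show that $Y\cap B'$ is regular. Fix $u\in Y\cap B'$, and let $\sigma=u\pi$ be the projection of $U'$ onto $\langle u\rangle$ along $W'$. On $U'$ put
\[
\mc I=\{\Phi+\Phi\circ\sigma:\Phi\in\mc I_0\},\qquad\mc M=\{\mu+\mu\circ\sigma:\mu\in\mc M_0\}.
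\]
The space $\mc I$ is closed under substitutions and satisfies (R1), and the components of its top forms lie in $\mc M$. Its zero set in $B'$ is $Y\cap B'$, because $\sigma v=u$ for $v\in B'$.

We claim that $\Phi=\Phi\circ\sigma$ whenever $\Phi\in\mc I_0$ and $\partial\Phi$ vanishes on $W'^R$. Every monomial involves at most $j$ coordinates. So, setting the others to zero, we may assume that $\Phi$ is a function of $x\in U'^j$. If $z=\pi x$ is independent, then $x=vz$ for some $v\in B'$, and (ii) gives $\Phi(x)=\Phi(vz)=\Phi(uz)=\Phi(\sigma x)$. Thus $\Phi+\Phi\circ\sigma$ vanishes outside a set of density at most $2^{j-R}<2^{-j}$, and the claim follows.

Since $\sigma$ kills $W'$, the claim gives (R2). Applied to $\mu(v_1,\dots,v_j)$, it shows that restriction to $W'$ is an isomorphism from $\mc M$ to $\mc M_0|_{W'}$. So (i) gives (R3). By (i), the forms of bias at least $2^{-R}$ vanish on $W'$, whence $\dim\mc M\le\kappa$.
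\end{proof}

A few coordinates of a regular cell see only a few of its equations. Let $\mc I_a$ consist of the members of $\mc I$ that depend only on the first $a$ coordinates, and let $X_a\subseteq U^a$ be their zero set. By (R2), $|\mc I_a|\le2^{\kappa a^j}$. Also $vz\in X_a$ for all $v\in Y$ and $z\in(\F^R)^a$.

\begin{lem}\label{l:marg}
Let $Y\subseteq U^R$ be a regular cell of width at most $\kappa$, where $a,\kappa\le R$ and $R\ge2^{j+2}$. Let $f:U^a\to[-1,1]$. For every independent $z\in(\F^R)^a$,
\begin{equation}\label{e:m1}
\E_{v\in Y}f(vz)=|\mc I_a|\;\E[f(x)1_{X_a}(x)\mid\pi x=z]+O(2^{-R}).
\end{equation}
Consequently, for a uniformly random $z\in(\F^R)^a$,
\begin{equation}\label{e:m2}
\E_{v\in Y,z}f(vz)+O(|\mc I_a|2^{a-R})=|\mc I_a|\,\E f1_{X_a}=\sum_{\Phi\in\mc I_a}\E f(-1)^\Phi.
\end{equation}
\end{lem}

\begin{proof}
After an invertible substitution we may write $v=(x,y)$ with $x=vz$, where $v$ ranges over a coset of $W^R$. On this coset $|\mc I|1_Y=\sum_{\Phi\in\mc I}(-1)^\Phi$. Let $\Phi\notin\mc I_a$. By (R2), applied to $\Phi(x,y)+\Phi(x,0)$, the form $\partial\Phi$ has a non-zero component involving $y$. This is also a component of the top form of $\Phi(x,y)+\Phi(x,y')$. So Cauchy--Schwarz and (R3) give $|\E f(x)(-1)^{\Phi(x,y)}|\le2^{-R^{j+2}/2^{j+1}}$. There are at most $2^{R^{j+1}}$ such $\Phi$, so together they contribute $O(2^{-R})$. The case $a=0$ shows that $Y$ has density $(1+O(2^{-R}))/|\mc I|$, and \eqref{e:m1} follows. For \eqref{e:m2}, note that $z$ is dependent with probability at most $2^{a-R}$.
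\end{proof}

Fix $\mc F$ and $R$, and put $g=1_{\mc F}$ and $Z=(\F^R)^r$. We next arrange that the second cells, pulled back to $Z$, have nearly the same top forms. Let $\ms A(\theta,\kappa,\lambda)$ be the class of $U$ with the following property. There are a regular cell $Y\subseteq U^R$ of width at most $\kappa$, a subset $Y^*$ of density at least $2^{-\lambda}$ in $Y$, and $(j,\lambda)$-cells
\[
Z_v=\{z\in Z:Q_{v,1}(z)=\dots=Q_{v,\lambda}(z)=0\}\qquad(v\in Y^*),
\]
such that $\E_{z\in Z_v}g(vz)\ge\theta$, and $\partial Q_{v,a}+\partial Q_{v',a}$ has partition rank at most $\lambda$, for all $v,v'\in Y^*$ and all $a$.

\begin{lem}\label{l:align}
Under the hypotheses of Proposition~\ref{p:merge},
\[
\ms T(\mc H,\eta,\kappa,K)\To_{j-1}\ms A(\theta/2,\kappa+\kappa',k^{O(1)}).
\]
\end{lem}

\begin{proof}
In this proof \emph{large} means at least $2^{-k^{O(1)}}$, and \emph{many} means a large fraction. These bounds do not depend on $R$ or $K$. As $R\ge k^{O(1)}$, the error in \eqref{e:m2} is negligible whenever $a\le k^{O(1)}$.

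By Lemma~\ref{l:reg} we may assume that $\mc H$ has density at least $\eta/2$ in a regular cell $Y\subseteq U^R$ of width at most $\kappa$. For $v\in\mc H\cap Y$ there is a $(j,k)$-cell in $Z$, of width at most $\kappa'$, on which $g(vz)$ has average at least $\theta$. Apply Lemma~\ref{l:prune} to $g(vz)-\theta/2$. We obtain polynomials $Q_{v,1},\dots,Q_{v,k}$, possibly with repetitions, of width at most $\kappa'$, on whose zero set $Z_v$ the average is at least $\theta/2$. Moreover, each $|\E_z(g(vz)-\theta/2)(-1)^{Q_{v,a}(z)}|$ is large.

To treat these polynomials together, put $X=U^{rk}$ and
\[
f(x_1,\dots,x_k)=\prod_a(g(x_a)-\theta/2),\qquad Q_v(z_1,\dots,z_k)=\sum_aQ_{v,a}(z_a).
\]
Let $v\in Y$ and $z\in Z^k$ be uniformly random. There are signs $s_v$, with $s_v=0$ for $v\notin\mc H$, such that $\E\,s_vf(vz)(-1)^{Q_v(z)}$ is large.

\step{Step 1: a global form.} Define $\mc D:X\to[-1,1]$ by $\mc D(x)=\E[s_v(-1)^{Q_v(z)}\mid vz=x]$, and $\mc D(x)=0$ if this event is empty. Then $\E f(vz)\mc D(vz)$ is large, and hence so is
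\[
\E\,\mc D(vz)^2=\E\,s_v\mc D(vz)(-1)^{Q_v(z)}\le\E_v\|\mc D\circ v\|_{U^{j+1}}.
\]
Raise this to the power $2^{j+1}$, use convexity, and apply \eqref{e:m2} with $a=rk(j+2)$. We find a polynomial $\Phi$ of degree at most $j$ such that
\[
\E_{x\in X,\,h\in X^{j+1}}(-1)^{\Phi(x,h)}\prod_{\omega\in\F^{j+1}}\mc D(x+h\omega)
\]
is large. Substitute $x=t_1+\dots+t_{j+1}$ and $h_l=t_l+t_l'$, and fix the $t'_l$. Every monomial of $\Phi$, and every factor with $\omega\ne0$, omits some $t_l$. So $\|\mc D\|_{U^{j+1}}$ is large by \eqref{e:cs}.

Therefore $\prod_\omega\mc D(x+h\omega)$ has a large Fourier coefficient for many $h\in X^{j-1}$. By Lemma~\ref{l:lin}, there are a multiaffine map $\Gamma:X^{j-1}\to X^*$ and signs $s'(h)$ such that $\E\,\mc D\,\Xi$ is large, where
\[
\Xi(x)=\E_{h\in X^{j-1}}\,s'(h)(-1)^{\Gamma(h)x}\prod_{\omega\ne0}\mc D(x+h\omega).
\]
The function $\mc D$ is supported on $X_{rk}$. So by \eqref{e:m2}, $\E\,\mc D(vz)\Xi(vz)=\E\,s_v\Xi(vz)(-1)^{Q_v(z)}$ is large. Thus $|\E_z\Xi(vz)(-1)^{Q_v(z)}|$ is large for many $v\in\mc H\cap Y$. Call these $v$ \emph{good}.

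Let $\beta$ be the $j$-linear part of $(h,x)\mapsto\Gamma(h)x$. For good $v$, expand $\Xi$, substitute $z=t_1+\dots+t_j$ and $h_l=h_l'+vt_l$ for $l<j$, and fix the $h'_l$. The summand becomes $(-1)^{(\partial Q_v+\beta\circ v)(t)}$ times factors that each omit some $t_l$. By \eqref{e:cs} and Theorem~\ref{t:rank},
\begin{equation}\label{e:close}
\partial Q_v+\beta\circ v\ \text{ has partition rank at most $k^{O(1)}$ for every good $v$.}
\end{equation}

\step{Step 2: the width.} Let $\mc M'$ be spanned by the components of $\beta$ and their permutations, so $\dim\mc M'\le k^{O(1)}$. The corresponding permuted components of $\partial Q_v$ span a space of dimension at most $\kappa'$. By \eqref{e:close}, the linear relations among them give a subspace $\mc N_v\le\mc M'$ of codimension at most $\kappa'$ such that $\gamma\circ v$ has partition rank at most $k^{O(1)}$ for all $\gamma\in\mc N_v$. Many good $v$ give the same subspace $\mc N$.

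Let $\gamma\in\mc N$. Then $\E_{v\in Y}\bias(\gamma\circ v)$ is large. By \eqref{e:m2} with $a=j$, so is $\E(-1)^{\gamma+\Phi}$ for some $\Phi\in\mc I_j$. By \eqref{e:cs}, $\gamma+\mu$ has large bias for a component $\mu\in\mc M$ of $\partial\Phi$. Hence $\mc M_0=\mc M+\mc M'$ is spanned by $\kappa+\kappa'$ forms together with forms of bias at least $2^{-R}$.

Partition $Y$ according to the form $\beta\circ v$. Each part is a $(j,R^{O(1)})$-cell whose top forms have components in $\mc M_0$. Choose a part in which the set of good $v$ has large density, and apply Lemma~\ref{l:reg} to the good $v$ in this part. By \eqref{e:close}, any two of them satisfy the condition on partition rank in the definition of $\ms A$.
\end{proof}

In the last lemma of this section we remove the dependence of the second cell on $v$. The idea is to look at $\binom mj$ points at once. What still depends on $v$ costs only about $m^{j-1}$ bits, which is less than one bit per point.

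\begin{lem}\label{l:descend}
Let $r,\kappa\le\lambda$, $\theta\ge2^{-\lambda}$ and $R\ge\lambda^{O(1)}$. Then, with size parameter $R$,
\[
\ms A(\theta,\kappa,\lambda)\To_{j-1}\ms T(\mc F,3^{1-j}\theta/16,\kappa).
\]
\end{lem}

\begin{proof}
Let $\ell$ be a large constant power of $\lambda$, and put $m=\ell^2$, $M=m+\ell$ and $N=\binom mj$. We may assume that $R\ge m^{O(1)}$. The letter $e$ ranges over the $j$-subsets of $[m]$. We write $\Lambda$ for any quantity bounded by $\lambda^{O(1)}m^{j-1/2}$, with the exponent of $\lambda$ independent of the choice of $\ell$. Thus $\Lambda\le N$.

For a tuple $(x,y_1,\dots,y_m,w_1,\dots,w_\ell)$ of elements of $U^r$, put $x_e=x+\sum_{l\in e}y_l$ and $y_e=(y_l)_{l\in e}$. Call the tuple \emph{rich} if $g$ has average at least $\theta/4$ on $x_e+\langle w_1,\dots,w_\ell\rangle$ for every $e$.

\step{Step 1: rich tuples.} We show that for some independent $\zeta\in Z^{M+1}=(\F^R)^{(M+1)r}$,
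\begin{equation}\label{e:rich}
\Pr_{v\in Y}[v\zeta\text{ is rich}]\ge2^{-\Lambda}.
\end{equation}
Fix $v_0\in Y^*$. By Lemma~\ref{l:part}(a), partition $Z$ into boxes $A=z+V^r$ with $\dim V=m^j$ on which all $Q_{v_0,a}$ are constant. On every such $A$, the top forms of the $Q_{v,a}$ have partition rank at most $\lambda$. View $\zeta=(z_0,\dots,z_M)$ as the affine map $\omega\mapsto z_0+\sum_l\omega_lz_l$ on $\F^M$. Let $\nu$ be the distribution of a random affine map into a random box $A$.

For $v\in Y^*$ we define another distribution, following the construction of cube measures by Host and Kra~\cite{HK}. Choose $z_0\in Z_v$ uniformly, and let $A$ be its box. Given $z_1,\dots,z_i$, put
\[
A_i=\{z\in A:z+\langle z_1,\dots,z_i\rangle\subseteq Z_v\},
\]
and choose $z_{i+1}$ uniformly subject to $z_0+z_{i+1}\in A_i$. By induction, $z_0$ is uniform in $A_i$ given $A$ and $z_1,\dots,z_i$. Since $A_M$ is invariant under translation by each $z_l$, every $\zeta(\omega)$ is uniform in $Z_v$.

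The non-empty set $A_i$ is cut out of $A$ by the derivatives of the $Q_{v,a}$ of order less than $j$ in the directions $z_1,\dots,z_i$. There are $O(\lambda m^{j-2})$ derivatives of order at most $j-2$. Those of order $j-1$ are affine, with linear parts $\partial Q_{v,a}(z_{l_1},\dots,z_{l_{j-1}},\cdot)$. In each term of a partition rank decomposition, the factor containing the last variable contains at most $j-2$ others. So these linear parts span a space of dimension $O(\lambda^2m^{j-2})$. Hence $A_i$ has density $2^{-O(\lambda^2m^{j-2})}$ in $A$, and our distribution is at most $2^\Lambda\nu$ pointwise.

With probability at least $\theta/2$, the function $g(v\zeta(\omega))$ has average at least $\theta/2$ on $\F^M$. Precompose $\zeta$ with a random affine automorphism of $\F^M$. This preserves $\nu$, and so preserves the pointwise bound. The average over a random $\ell$-dimensional affine subspace of $\F^M$ has variance at most $2^{-\ell}$. So by Chebyshev's inequality and a union bound over $e$, the tuple $v\zeta$ is now rich with probability at least $\theta/4$. It follows that $v\zeta$ is rich with probability at least $2^{-\Lambda}$ when $v\in Y$ and $\zeta\sim\nu$ are chosen independently. Under $\nu$, the tuple $\zeta$ is dependent with probability at most $2^{(M+1)r-m^j}$, which is much smaller. This proves \eqref{e:rich}.

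\step{Step 2: independent variables.} Let $\mc B$ be the space of $j$-linear forms on $U^r$ with all components in $\mc M$, and let $a=(M+1)r$. A symmetric form on $(U^r)^{M+1}$ is determined by $\binom{M+j}j$ forms on $U^r$. So (R2) gives $|\mc I_a|\le|\mc B|^{N}2^\Lambda$. By (R1), $\beta(y_e)=0$ on $X_a$ for all $\beta\in\mc B$ and all $e$. Apply \eqref{e:m1} to \eqref{e:rich}, and then fix $w_1,\dots,w_\ell$ by averaging. Put
\[
\bar g(\xi)=\E_{b\in\langle w_1,\dots,w_\ell\rangle}g(\xi+b),\qquad\Omega=\{\xi\in U^r:\bar g(\xi)\ge\theta/4\}.
\]
From now on $x,y_1,\dots,y_m$ are independent random variables, each uniform in a coset of $W^r$, and
\begin{equation}\label{e:indep}
\Pr[x_e\in\Omega\text{ and }\beta(y_e)=0\text{ for all $e$ and all }\beta\in\mc B]\ge|\mc B|^{-N}2^{-\Lambda}.
\end{equation}

Let $\mc S\le\mc B$ consist of the symmetric forms. For $\beta\in\mc S$, the polynomial $\beta(h,h,h_3,\dots,h_j)$ is linear in $h$, so it has degree less than $j$. It lies in $\mc I$, so it is zero by (R2). Hence, in coordinates, $\beta$ is the top form of $\sum_{i_1<\dots<i_j}\beta_{i_1\dots i_j}\xi_{i_1}\cdots\xi_{i_j}$. Let $P$ be a list of polynomials on $U^r$ whose top forms are a basis of $\mc S$. It has length at most $\kappa r^j$ and width at most $\kappa$.

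The value $P(x_e)$ is the sum of the derivatives of $P$ at $x$ along the subtuples of $y_e$. In the event \eqref{e:indep} the derivatives of order $j$ vanish, and the others take at most $2^\Lambda$ joint values. So there are level sets $C_e$ of $P$ such that \eqref{e:indep} still holds with $x_e\in\Omega\cap C_e$ in place of $x_e\in\Omega$.

\step{Step 3: removing the multilinear conditions.} Put
\[
p_1=\Pr[x_e\in\Omega\cap C_e\text{ for all }e],\qquad p_0=\Pr[x_e\in C_e\text{ for all }e].
\]
The probability just obtained is the average over $(\beta_e)\in\mc B^N$ of
\begin{equation}\label{e:term}
\E\prod_e1_{\Omega\cap C_e}(x_e)(-1)^{\beta_e(y_e)}.
\end{equation}
Suppose that some $\beta_{e_0}(y_{e_0})$ is not symmetric in $y_l$ and $y_{l'}$. For $e\ni l,l'$, let $\beta'_e\in\mc B$ be the sum of $\beta_e$ and its image under the exchange of these two variables. Fix all variables other than $y_l$ and $y_{l'}$, apply \eqref{e:sym}, and average. The eighth power of \eqref{e:term} is then at most $\E\prod_{e\ni l,l'}(-1)^{\beta'_e(y_e)}$, where $y_l$ and $y_{l'}$ now range over $W^r$. Every $e\ne e_0$ omits an element of $e_0$, and $\beta'_{e_0}\ne0$. So \eqref{e:cs} and (R3) show that \eqref{e:term} is at most $2^{-R}$ in absolute value, which is negligible.

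The remaining terms make up a $(|\mc S|/|\mc B|)^N$ fraction of all terms, and each is at most $p_1$. Therefore $p_1\ge|\mc S|^{-N}2^{-\Lambda}$. Next expand the indicators of the $C_e$ in $p_0$ as averages of phases. By \eqref{e:cs} and (R3), every non-trivial term is at most $2^{-R}$. So $p_0\le2|\mc S|^{-N}$, and hence $p_1/p_0\ge2^{-N}$.

\step{Step 4: a single cube.} Starting from the event that defines $p_0$, impose the $N$ conditions $x_e\in\Omega$ one at a time. One of them has conditional probability at least $1/2$. After relabelling, let it be $e=\{1,\dots,j\}$. Let $\Pi$ be the product of the indicators of the conditions imposed at that moment on the $x_{e'}$ with $e'\ne e$. Since $\bar g\ge(\theta/4)1_\Omega$,
\[
\E\,1_{C_e}(x_e)\big(\bar g(x_e)-\theta/16\big)\,\Pi\ge\theta p_1/16\ge2^{-R}.
\]
By averaging, we may replace $\bar g(x_e)$ by $g(x_e+b)$ for a fixed $b$, and fix $y_l$ for $l>j$. Put $\xi=x_e+b$. For $l\le j$, write $y_l$ as a constant plus $h_l\in W^r$. Then $\xi,h_1,\dots,h_j$ are independent, and $x_{e'}$ is a constant plus $\xi+\sum_{l\in e\setminus e'}h_l$. So $\Pi$ has the form $\prod_{\omega\in\F^j\setminus\{0\}}J_\omega(\xi+h\omega)$. Averaging over $h_j$ turns the factors with $\omega_j=1$ into a function $H(h_1,\dots,h_{j-1})$.

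We have reached \eqref{e:cube} with $i=j-1$, for the functions $g1_{C_e+b}$ and $(\theta/16)1_{C_e+b}$, on a box of codimension $R$. Proposition~\ref{p:cube} takes us to subspaces with a tight box $B'$ such that $g$ has average more than $3^{1-j}\theta/16$ on $B'\cap(C_e+b)$. This set is a $(j,\kappa r^j+r^2)$-cell of width at most $\kappa$.
\end{proof}

Proposition~\ref{p:merge} follows from Lemmas~\ref{l:align} and~\ref{l:descend}.

\section{Composition and proofs of the main results}\label{s:proofs}

We keep the assumptions of Section~\ref{s:merge} and its constant $c$ until Theorem~\ref{t:comp} is proved. We first show that moves of lower degree can be carried past a cell of degree $j$ without changing its width.

\begin{lem}\label{l:commute}
Let $\mc F$ be an $r$-family and $\mc F'$ an $r'$-family. Let $r,r',\kappa,\kappa'\le k$ and $\theta,\theta'\ge2^{-k}$.
\begin{itemize}
\item[(a)] For $R>r$, every member of $\ms T(\mc F,\theta,\kappa,k)$ of dimension at least $(kR)^{O(1)}$ lies in $\ms T(\ms D(\mc F,\theta/8)^R,2^{-O(k)},\kappa,(kR)^{O(1)})$. In particular, $\ms T(\mc F,\theta,\kappa,k)\To_j\ms D(\mc F,\theta/8)$ in one move.
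\item[(b)] If $\ms D(\mc F,\theta/8)\To_{j-1}\ms T(\mc F',\theta',\kappa',k)$, then
$\ms T(\mc F,\theta,\kappa,k)\To_{j-1}\ms T(\mc F',c\theta',\kappa+\kappa')$.
\end{itemize}
\end{lem}

\begin{proof}
(a) Apply Lemma~\ref{l:part}(b) to the equations of the given cell $Y$ and to $F=1_Y(1_{\mc F}-\theta/2)$, whose average is $2^{-O(k)}$ or more. The resulting boxes lie in $Y$, and $\mc F$ has density at least $\theta/2$ in them. Now use (B1).

(b) Let $\ms P_0,\dots,\ms P_b$ be the given chain, with parameters $(k,C)$. Let $R_b$ be a large constant power of $k$, and let each $R_{i-1}$ be a large constant power of $R_i$. By (a), we start in $\ms T(\ms P_0^{R_0},2^{-O(k)},\kappa,R_0^{O(1)})$. The moves have degree $j-1$, so
\[
\ms P_{i-1}^{R_{i-1}}\subseteq\ms T(\ms P_i^{R_i},2^{-k^C},0,R_i^C).
\]
Proposition~\ref{p:merge} therefore takes us to $\ms T(\ms P_i^{R_i},c2^{-k^C},\kappa)$ for $i=1,\dots,b$ in turn. Since $\ms P_b=\ms T(\mc F',\theta',\kappa',k)$, one more application finishes the proof.
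\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:comp}]
We use induction on $j$. The case $j=1$ has been proved, so let $j\ge2$, and put $\eps_j=c^3/32$. We first find $K_1=k^{O(1)}$ such that
\begin{equation}\label{e:add}
\ms T(\mc F_t,8\eps_j,\kappa)\To_{j-1}\ms T(\mc F_{t+1},c^2/2,\kappa+K_1)
\end{equation}
for all $t<T$ and all $\kappa\le TK_1$, with parameters $(k,O(1))$.

Let $\ms P_0,\dots,\ms P_b$ be the chain given for the step from $t$ to $t+1$. Choose $R_b,\dots,R_1$ as in the last proof; they do not depend on $\kappa$. Put $\mc G_i=\ms P_i^{R_i}$ and $\eta_i=2^{-k^C}$ for $1\le i\le b$. Also put $\mc G_{b+1}=\mc F_{t+1}$, $\eta_{b+1}=1/2$ and $R_{b+1}=r$. For some $K_0=k^{O(1)}$, Definition~\ref{d:move} gives
\[
\ms D(\mc F_t,\eps_j)\sqsubseteq\ms T(\mc G_1,c\eta_1,K_0,K_0).
\]
It also gives $\mc G_i\subseteq\ms T(\mc G_{i+1},\eta_{i+1},R_{i+1}^{C+j},R_{i+1}^C)$ for $1\le i\le b$. So Proposition~\ref{p:merge}, with the whole space as the first cell, shows that
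\[
\ms D(\mc G_i,c^2\eta_i/8)\To_{j-1}\ms T(\mc G_{i+1},c\eta_{i+1},K_0,K_0).
\]
Apply Lemma~\ref{l:commute}(b) to these $b+1$ relations in turn. From $\ms T(\mc F_t,8\eps_j,\kappa)$ we pass through the classes $\ms T(\mc G_i,c^2\eta_i,\kappa+iK_0)$. This proves \eqref{e:add} with $K_1=(C+1)K_0$.

Now take $R=k^{O(1)}$ sufficiently large, and put $\mc H_t=\ms T(\mc F_t,c^2/4,tK_1)^R$. By Proposition~\ref{p:merge}, then \eqref{e:add}, and then sampling,
\begin{align*}
\ms D(\mc H_t,\eps_{j-1})&\To_{j-1}\ms T(\mc F_t,8\eps_j,tK_1)\\
&\To_{j-1}\ms T(\mc F_{t+1},c^2/2,(t+1)K_1)\sqsubseteq\ms D(\mc H_{t+1},1/2).
\end{align*}
The constants do not depend on $t$, so the induction hypothesis applies to $\mc H_0,\dots,\mc H_T$. Combining it with sampling, Proposition~\ref{p:merge} and Lemma~\ref{l:commute}(a), we obtain
\begin{align*}
\ms D(\mc F_0,1/2)\sqsubseteq\ms D(\mc H_0,1/2)&\To_{j-1}\ms D(\mc H_T,\eps_{j-1})\\
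&\To_{j-1}\ms T(\mc F_T,8\eps_j,TK_1)\To_j\ms D(\mc F_T,\eps_j).
\end{align*}
The number of moves in this last chain depends only on $j$.
\end{proof}

It remains to build the nested sparse affine subspaces described in the introduction.

\begin{proof}[Proof of Theorem~\ref{t:main}]
The case $d=1$ is trivial, so let $j=d-1\ge1$. Let $G=\F^n$, with the zero vector left uncoloured. Call an affine subspace \emph{$\alpha$-sparse} if some colour used by $\chi_0$ has density at most $\alpha$ in it. Fix a complete flag of subspaces of $G$. By intersection, every subspace inherits a complete flag $U=U_0\supset U_1\supset\cdots$. Call $U_{l-1}\setminus U_l$ the \emph{$l$th layer} of $U$. Let $\ms S(t,\alpha)$ be the class of subspaces whose first $t$ layers are $\alpha$-sparse. Put
\[
T=2^ds,\qquad\alpha_t=2^{-s}\big(4(2T)^d\big)^{t-T},
\]
and choose $k=s^{O(1)}$ with $k\ge T$ and $\alpha_0\ge2^{-k}$. Below, $\alpha_0\le\alpha\le1$.

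\step{One layer.} We show that the class $\ms P_0$ of all subspaces satisfies $\ms P_0\To_j\ms S(1,\alpha)$ in $d$ moves. Let $\alpha'=3^{-d}\alpha/8$, and list the non-zero vectors of $\F^d$ as $\omega_1,\dots,\omega_{2^d-1}$. For a random $v\in U^d$, let $p_i$ be the probability that $v\omega_l$ has colour $\chi_0(\omega_l)$ for all $l\le i$. Then $p_0=1$. Also $p_{2^d-1}=0$, because a map $v$ satisfying all the conditions is injective and so is a $\chi_0$-instance. Let $i$ be least with $p_i\le\alpha'p_{i-1}$. Then
\[
2\alpha'p_{i-1}-p_i\ge\alpha'p_{i-1}\ge(\alpha')^{2^d}.
\]
Extend $\omega_i$ to a basis of $\F^d$. Put $x=v\omega_i$, and let $h$ be the image of the other basis vectors. The left side is then an average as in \eqref{e:cube}, with $B=U$ and $h\in U^{d-1}$, where $g=2\alpha'$ and $g'$ is the indicator of the colour $\chi_0(\omega_i)$. By Proposition~\ref{p:cube}, in $d-1$ moves we reach subspaces $\langle x\rangle\oplus W$ for which $x+W$ is $\alpha/4$-sparse.

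One more move aligns $x+W$ with the flag. We have $W_1=W\cap G_l$ for some $l$. The set $x+W$ consists of two cosets of $W_1$, and at most one of them meets $G_l$. Let $x'+W_1$ be one that does not. It is $\alpha/2$-sparse, and it is the first layer of $\langle x'\rangle+W_1$. Passing to a random subspace of $\langle x'\rangle+W_1$ is, by sampling, a move to $\ms S(1,\alpha)$.

\step{A further layer.} Let $\ms P_0,\dots,\ms P_d$ be the chain just found. For $t<T$ put
\[
\ms P_i'=\{U\in\ms S(t,(2T)^i\alpha):U_t\in\ms P_i\}.
\]
We claim that every $U\in\ms P'_{i-1}$ moves to $\ms P'_i$. Given $R$, take the cell in $U_t^{R-t}$ provided by the move from $U_t$ to $\ms P_i$. Its product with the first $t$ layers of $U$ is a cell in $U^R$. Let $(x_1,\dots,x_t,v)$ be a random element of it, with span $U'$. Then $U'_t=\langle v\rangle$, and for $l\le t$ the $l$th layer of $U'$ is $x_l+\langle x_{l+1},\dots,x_t,v\rangle$. For each fixed $v$, a random point of this layer is uniform in the $l$th layer of $U$. So Markov's inequality gives $U'\in\ms S(t,(2T)^i\alpha)$ with probability at least $1/2$. This proves the claim, and therefore
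\begin{equation}\label{e:layer}
\ms S(t,\alpha)\To_j\ms S(t+1,(2T)^d\alpha).
\end{equation}

\step{All the layers.} Let $r=k^{O(1)}$ be large, and put $\mc F_t=\ms S(t,\alpha_t)^r$. By sampling, a random $r$-dimensional subspace of $U$ meets each of the first $T$ layers of $U$ with probability close to $1$. Its own first $T$ layers are then these intersections, and with probability close to $1$ their colour densities are within $\alpha_0/2$ of those in $U$. Together with \eqref{e:layer}, this gives
\[
\ms D(\mc F_t,\eps_j)\sqsubseteq\ms S(t,2\alpha_t)\To_j\ms S(t+1,\alpha_{t+1}/2)\sqsubseteq\ms D(\mc F_{t+1},1/2).
\]
The family $\mc F_0$ consists of all $r$-dimensional subspaces. So Theorem~\ref{t:comp} shows that $\{G\}\To_j\ms D(\mc F_T,\eps_j)$. If $n\ge s^C$ with $C=C(d)$ large, we can carry out this bounded number of moves, each time passing to a subspace whose dimension is a fixed root of the previous dimension. Hence $\mc F_T$ is non-empty.

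So some subspace has $T$ layers that are $2^{-s}$-sparse. As $\chi_0$ uses fewer than $2^d$ colours, the same colour is sparse in $s$ of these layers. Choose a random vector from each of the $s$ layers. These vectors are linearly independent, and each of their $2^s-1$ non-zero combinations is uniform in the outermost layer that it involves. With positive probability none of the combinations has that colour, and their span is the required subspace.
\end{proof}

\end{document}
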